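# Waldhausen's chromatic convergence conjecture fails for the $E(n)$-local spheres

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that for every prime $p$ the map $K(\mathbb S_{(p)})\to\lim_n K(L_n\mathbb S)$ is not surjective on $\pi_{2p-2}$. This disproves the $E(n)$-local form of Waldhausen's chromatic convergence conjecture. The same argument disproves Rognes's $p$-complete form. The extra classes come from the fibre of a linearisation map.

## 1. Introduction

Fix a prime $p$. Write $\mathbb S$ for the $p$-local sphere spectrum and $\mathbb S_p$ for its $p$-completion.

The linearisation map $A(*)\to K(\mathbb Z)$ (see [Hü]) compares the algebraic $K$-theory of spaces with that of rings. Waldhausen [W] proposed to recover what it loses from the chromatic tower, one height at a time. His *chromatic convergence conjecture* says that this process converges. It has three forms in the literature [BMY1, BMY2], asserting respectively that the following maps are equivalences:

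$$K(\mathbb S)\to\lim_n K(L_n\mathbb S),\tag{1}$$
$$K(\mathbb S_p)\to\lim_n K(L_n\mathbb S_p),\tag{2}$$
$$K(\mathbb S)\to\lim_n K(L_n^f\mathbb S).\tag{3}$$

Waldhausen's own formulation corresponds to (3). He assumed the telescope conjecture, since disproved [BHLS], under which (3) is the same as (1). Form (2) is due to Rognes.

**Previous results.**

- McClure and Staffeldt [MS] proved convergence for the connective covers $\tau_{\ge0}L_n\mathbb S$.
- Blumberg, Mandell and Yuan proved that the analogues of (1) and (2) for $p$-complete $TC$ are equivalences [BMY1]. They also proved that (3) is $p$-locally the inclusion of a summand [BMY2]. The January 2026 version of [BMY2] states both (1) and (3) as conjectures.
- Levy [Le] described $K(L_1\mathbb S_p)$ in terms of $TC$ and found infinitely generated torsion in it. He left open how far such methods reach at higher heights.

We show that infinitely many classes at height one, which do not come from the sphere, lift through the entire tower.

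**Theorem A.** *For every prime $p$ there are classes $\xi_2,\xi_3,\ldots\in\pi_{2p-2}\lim_nK(L_n\mathbb S)$ with the following property. If a finite integral combination $\sum c_r\xi_r$ maps into the image of*
$$\pi_{2p-2}K(\mathbb S_p)^\wedge_p\to\pi_{2p-2}K(L_1\mathbb S_p)^\wedge_p,$$
*then every $c_r$ is divisible by $p$.*

*Consequently neither (1) nor (2) is an equivalence, even after $p$-completion. In each case the cokernel on $\pi_{2p-2}$ has an infinite-dimensional $\mathbb F_p$-vector space as a subquotient.*

We do not decide whether (3) is an equivalence.

The proof uses a Dundas–Goodwillie–McCarthy theorem for certain nonconnective categories (Theorem 4.2), together with the following finiteness theorem.

**Theorem B.** *For every $p$ and $n\ge1$ there is an even periodic Landweber exact $\mathbb E_\infty$-ring $R$, with an action of a finite $p$-group $G$, such that $T=R^{hG}$ is descendable over $L_n\mathbb S$ and the $T$-based Adams spectral sequences of all spectra have a common horizontal vanishing line on the $E_2$-page.*

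For Morava $E$-theory in place of $T$ this fails once $n\ge p-1$, because the stabiliser groups have $p$-torsion. Theorem B is an $E(n)$-local relative of the finite resolutions in [GHMR, He].

**Idea of the proof.** An automorphism $\sigma$ of a formal group of height $h$ in characteristic $p$ has an invariant $\frac1h\log\operatorname{Nrd}(\sigma)\in\mathbb Q_p$. This number does not change when the height jumps. It therefore gives infinitely many idempotents in $THH$ of a synthetic model of $L_n\mathbb S$, for every $n$. We use them to cut the first $p$-torsion class in the fibre of linearisation into infinitely many pieces. The height one arguments of [Le] and [BHLS], where continuous functions on $\mathbb Z_p$ appear in $THH$, are the model for this.

**Conventions.** Spectra are $p$-local, apart from $K$-theory spectra. $K$ is nonconnective $K$-theory. Ring spectra are $\mathbb E_\infty$ unless stated otherwise. Put $\kappa=\overline{\mathbb F}_p$. Let $\Gamma_h$ be the formal group of height $h$ over $\kappa$, let $S_h$ be its automorphism group, and let $E_h$ be its Lubin–Tate spectrum. The $p$-adic valuation is $\operatorname{val}$.

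A commutative algebra $B$ is *descendable* if the unit lies in the thick ideal generated by $B$. Equivalently, the map $\operatorname{fib}(\mathbf 1\to B)\to\mathbf 1$ is tensor-nilpotent. In that case $F(\mathbf 1)\simeq\operatorname{Tot}F(B^{\otimes\bullet+1})$ for every exact functor $F$ to spectra [Ma, §3]. By Hopkins and Ravenel, $E_n$ is descendable over $L_n\mathbb S$ [Ra, Chapter 8].

## 2. Charts

A *geometric point* of a commutative ring is a homomorphism to an algebraically closed field. If $R$ is even periodic, a geometric point $y$ of $\pi_0R$ carries a formal group $\Gamma_y$.

**Definition 2.1.** A *chart* is a pair $(R,G)$, where $R$ is an even periodic Landweber exact ring of bounded height and $G$ is a finite group acting on $R$. We require that the stabiliser $G_y$ of every geometric point acts faithfully on $\Gamma_y$.

If $(R,G)$ and $(R',G')$ are charts, so are $(R,H)$ for $H\subset G$ and $(R\otimes R',G\times G')$. Indeed, the points of $\pi_0(R\otimes R')$ are triples $(y,y',\phi\colon\Gamma_y\cong\Gamma_{y'})$. The stabiliser of such a triple consists of the pairs $(g,g')\in G_y\times G'_{y'}$ with $g'\phi=\phi g$. In particular, **it injects into each factor**.

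**Lemma 2.2.** *Let $(R,G)$ be a chart.*

(a) *The functor $X\mapsto(R\otimes X)^{hG}$ on spectra with $G$-action preserves colimits. Hence $R^{hG}\otimes R'^{hG'}\simeq(R\otimes R')^{h(G\times G')}$ for any second chart.*

(b) *The map $\pi_0R^{hG}\to\pi_0R$ is integral. The geometric points of $\pi_0R^{hG}$ are the $G$-orbits of geometric points of $\pi_0R$.*

(c) *Let $O$ be a finite $G$-set on which every $G_y$ has a fixed point. Then $R^{hG}\to\operatorname{Map}(O^{\bullet+1},R)^{hG}$ is contractible as a cochain complex in the homotopy category of spectra.*

These are standard consequences of nilpotence in the sense of [MNN] and of Dress induction [Dr]. We give the argument.

*Proof.* (a) Let $n$ bound the height, so that $R$ is $L_n$-local. The group $G$ acts freely on the geometric points of $\pi_0(R\otimes E_n)$. That ring therefore has an element of trace one, so $R\otimes E_n$ is a retract of an induced object. By descendability of $E_n$, the spectrum $R$ lies in the thick subcategory generated by induced objects. This gives (a).

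(b) By the same fact, the homotopy fixed point spectral sequence has a horizontal vanishing line on a finite page. Its positive filtration is killed by a power of $p$. Thus $\pi_0R^{hG}\to(\pi_0R)^G$ has nilpotent kernel and is an isomorphism after inverting $p$. By the Leibniz rule, its image contains a $p^m$-th power of every element, for some $m$. So it is a bijection on geometric points, and (b) follows from the corresponding statement for $(\pi_0R)^G$.

(c) Fix $y$ and put $H=G_y$. The transfer of $z\in\pi_0R^{hH}$ has value $\sum_{gH}z(g^{-1}y)$ at $y$. By (b), the character $z\mapsto z(y)$ differs from all the other characters in this sum. By linear independence of characters, some transfer is nonzero at $y$.

The transfers from stabilisers therefore generate the unit ideal. So some $z\in\pi_0\operatorname{Map}(O,R)^{hG}$ has transfer one. Multiplying by $z$ in the first variable and transferring along that variable is a contracting homotopy. ∎

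**Construction 2.3.** Fix $n\ge1$ and let $Q$ be $p$-local periodic complex bordism. For a finite nonempty set $I$, the ring $\pi_0Q^{\otimes I}$ classifies formal groups with an $I$-tuple of coordinates.

Each $S_h$ is compact $p$-adic analytic, so it has finitely many conjugacy classes of finite $p$-subgroups [DDMS, Chapter 4]. Choose a finite $p$-group $G$ containing a copy of every finite $p$-subgroup of $S_1,\dots,S_n$. Let $V\subset\operatorname{Spec}\pi_0Q^{\otimes G}$ be the open set where the height is at most $n$ and the coordinates are pairwise distinct.

For each conjugacy class of finite $p$-subgroups $F\subset S_h$ with $h\le n$, choose an $F$-equivariant injection of $G$ into the set of coordinates on $\Gamma_h$. This gives finitely many points of $V$. By prime avoidance there is an element $\delta$ that vanishes outside $V$ and is nonzero at all $G$-translates of these points. Put
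$$\Delta=\prod_{g\in G}g\delta,\qquad R=Q^{\otimes G}[\Delta^{-1}],\qquad T=R^{hG}.$$
Since the coordinates are distinct, $(R,G)$ is a chart. It has the following property.

> $(*)$ For $1\le h\le n$ and every finite $p$-subgroup $F\subset S_h$, there is a $G$-tuple of coordinates on $\Gamma_h$ with $\Delta\ne0$ whose $G$-orbit is preserved by $F$.

Lifting such a tuple to the universal deformation gives a unit-preserving map $T\to R\to E_h$. Taking $h=n$ shows that $T$ is descendable over $L_n\mathbb S$.

## 3. Finite cohomological dimension

Keep $R$, $G$ and $T$ as in Construction 2.3. Let $\mathcal N$ be the abelian category of additive functors from spectra to abelian groups that preserve filtered colimits. Theorem B is the case $N=\pi_0(X\otimes-)$ of the following statement.

**Theorem 3.1.** *There is an integer $d$ such that $H^s\big(N(T^{\otimes\bullet+1})\big)=0$ for all $s>d$ and all $N\in\mathcal N$.*

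We first prove an algebraic lemma, using Serre's trick of taking a product over cosets [Se]. In the lemma, tensor products are over $\kappa$.

**Lemma 3.2.** *Let a compact $p$-adic analytic group $W$ act continuously on a discrete commutative $\kappa$-algebra $A$. Suppose that all geometric points have finite stabilisers, and that every finite $p$-subgroup fixes a $\kappa$-point. Then there is a $d$ such that*
$$H^s\big((M\otimes A^{\otimes\bullet+1})^W\big)=0$$
*for all $s>d$ and all discrete $\kappa[W]$-modules $M$.*

*Proof.* By transfer we may assume that $W$ is pro-$p$. Choose a torsion-free open normal subgroup $U$ of finite cohomological dimension $e$. Write $\mathcal O(Z)$ for the locally constant $\kappa$-valued functions on a profinite set $Z$.

The trivial $U$-module $\kappa$ has a resolution of length $e$ by sums of copies of $\mathcal O(U)$. Let $J^\bullet$ be the corresponding cosimplicial module, and let $\tilde J^\bullet$ be its levelwise tensor induction from $U$ to $W$. The normalised complex of $\tilde J^\bullet$ vanishes above degree $d=e[W:U]$. Each $\tilde J^i$ is an equivariant module over $\mathcal O(Z)$, where $Z=\operatorname{Map}_U(W,U)$. Since $U$ acts freely on $Z$, all stabilisers in $Z$ are finite.

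*Claim 1: $A\to A\otimes\tilde J^\bullet$ is a $W$-equivariant cosimplicial homotopy equivalence.*

The group $U$ acts freely on geometric points of $A$. So Galois descent identifies discrete $U$-equivariant $A$-modules with $A^U$-modules. Each $A\otimes J^i$ is a transfinite extension of copies of $A$, and hence corresponds to a free module. Therefore $A\to A\otimes J^\bullet$ is a homotopy equivalence of cosimplicial $U$-equivariant $A$-modules. Tensor induction over $A$, like any functor, preserves cosimplicial homotopies. This proves the claim.

*Claim 2: for every discrete equivariant $\mathcal O(Z)$-module $M'$, the complex $M'^W\to(M'\otimes A^{\otimes\bullet+1})^W$ is exact.*

By passing to filtered colimits, we may replace $A$ by a finite-dimensional subrepresentation $A_0$ containing $1$. Let $X$ be the set of linear forms $\phi$ on $A_0$ with $\phi(1)=1$. Every finite subgroup of $W$ has a fixed point in $X$.

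Choose an open normal subgroup $U'$ acting trivially on $A_0$. The finite group $W/U'$ acts on the profinite set $Z/U'$, which is thus a finite disjoint union of invariant clopen sets, each mapping equivariantly to one of its orbits. The stabilisers are images of finite subgroups of $W$. Hence there is a locally constant equivariant map $Z\to X$. It gives an equivariant retraction of $M'\to M'\otimes A_0$. Applying the retraction to the first factor of $A_0$ contracts the complex.

The two claims, applied to the double complex $(M\otimes\tilde J^i\otimes A^{\otimes k+1})^W$, identify the cohomology in question with that of $(M\otimes\tilde J^\bullet)^W$. This vanishes above degree $d$. ∎

*Proof of Theorem 3.1.* Say that $N$ is *bounded by $d$* if it satisfies the conclusion. This condition is closed under extensions and filtered colimits. If the target, kernel and cokernel of a map $N\to N'$ are bounded by $d$, then $N$ is bounded by $d+1$.

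Put $R_k=R^{\otimes k+1}$, $G_k=G^{k+1}$ and $Y_k=\operatorname{Spec}\pi_0R_k$. Then $T^{\otimes k+1}=R_k^{hG_k}$.

Say that $N$ has *level $\ge j$* if $N(X\otimes R^{hH})=0$ for all $X$ and all $H\subset G$ with $|H|<p^j$. The same vanishing then holds for $R_k^{hH}$ with $H\subset G_k$ and $|H|<p^j$, because this ring is an algebra over $R^{h\bar H}$, where $\bar H$ is a projection of $H$.

We prove by descending induction on $j$ that the functors of level $\ge j$ have a common bound. If $p^j>|G|$, such functors vanish on $T$-modules. So let $p^j\le|G|$, assume the statement for $j+1$, and let $N$ have level $\ge j$.

**Step 1: norms and base change.** Let $H\subset G_k$ have order $p^j$. The $\mathbb E_\infty$-structure gives a norm $\operatorname{Nm}_H\colon\pi_0R_k\to\pi_0R_k^{hH}$. It is multiplicative and $H$-invariant, and it is additive modulo transfers from proper subgroups. Those transfers act as zero on $N(X\otimes R_k^{hH})$.

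The norm therefore makes $N(X\otimes R_k^{hH})$ a module over $\pi_0R_k$, and in fact over the coordinate ring $\mathcal O(Y_k^H)$ of the fixed scheme. If $H$ fails to inject into some factor of $G_k$, then $Y_k^H$ is empty and the module is zero.

Otherwise, consider a coface map $R_{k-1}\to R_k$ and identify $H$ with its image in $G_{k-1}$. We claim that
$$N(X\otimes R_{k-1}^{hH})\otimes_{\mathcal O(Y_{k-1}^H)}\mathcal O(Y_k^H)\xrightarrow{\ \cong\ }N(X\otimes R_k^{hH}).\tag{4}$$

We use the splitting of norms into induced summands, as in [HHR]. Since $H$ acts freely on the new copy of $G$, we can write $Q^{\otimes G}=Q'^{\otimes H}$ with $Q'$ a tensor power of $Q$. Choose a basis $\mathcal B$ of the free $\pi_0R_{k-1}$-module $\pi_0(R_{k-1}\otimes Q')$. Taking the $H$-indexed tensor power of $\mathbb S[\mathcal B]\to R_{k-1}\otimes Q'$ gives an equivariant equivalence
$$R_{k-1}\otimes\mathbb S[\operatorname{Map}(H,\mathcal B)]\simeq R_{k-1}\otimes Q'^{\otimes H}.$$

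By Lemma 2.2(a), the homotopy fixed points split as a sum over the orbits of $\operatorname{Map}(H,\mathcal B)$. Only the constant maps survive $N(X\otimes-)$. The summand for $b\in\mathcal B$ is included by multiplication by $\operatorname{Nm}_H(b)$.

On the other hand, the fixed scheme of $\operatorname{Spec}\pi_0(R_{k-1}\otimes Q'^{\otimes H})$ is the restriction of $\operatorname{Spec}\pi_0(R_{k-1}\otimes Q')$ to $Y_{k-1}^H$. Its coordinate ring is therefore free on $\mathcal B$. This proves (4) before inverting the new copy of $\Delta$. Inverting $\Delta$ corresponds to inverting $\operatorname{Nm}_H(\Delta)$ on homotopy fixed points, so (4) follows.

**Step 2: reduction to one height.** Let $v_i\in\pi_0R$ be the coefficient of $x^{p^i}$ in the $p$-series for one of the coordinates. Put $I_h=(v_0,\dots,v_{h-1})$ and $u_i=\operatorname{Nm}_G(v_i)\in\pi_0T$. By Lemma 2.2(b), the vanishing locus of $u_0,\dots,u_{h-1}$ in $\operatorname{Spec}\pi_0T^{\otimes k+1}$ is the locus of height $\ge h$, whichever tensor factor these elements are taken from.

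Say that $N$ has *height $\ge h$* if $u_0,\dots,u_{h-1}$ act locally nilpotently on every $N(X\otimes T)$. Say it has *pure height $h$* if in addition $u_h$ acts invertibly.

If $N$ has height $\ge h$, then $N(X\otimes T^{\otimes k+1})[u_h^{-1}]$ does not depend on the factor from which $u_h$ is taken. We may therefore define
$$N'(X)=H^0\big(N(X\otimes T^{\otimes\bullet+1})[u_h^{-1}]\big).$$
When $X$ is replaced by $X\otimes T$, the cosimplicial object splits, and we may take $u_h$ from the new factor. So $N'(X\otimes T)=N(X\otimes T)[u_h^{-1}]$.

Thus $N'$ has pure height $h$, and the kernel and cokernel of $N\to N'$ have height $\ge h+1$. All three have level $\ge j$. Functors of height $\ge n+1$ vanish on $T$-modules. It therefore suffices to treat $N$ of pure height $h\le n$.

If $h=0$, the complex is $N(\mathbb Q\otimes T^{\otimes\bullet+1})$. It is exact in positive degrees because $\mathbb Q\to\mathbb Q\otimes T$ splits. So let $h\ge1$.

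For $|H|=p^j$, the group $N(X\otimes R^{hH})$ is a retract of $N(X\otimes R^{hH}\otimes T)$, linearly for the action of $\pi_0T$ through $R^{hH}$. The restriction of $u_i$ to $H$ is $\operatorname{Nm}_H(\prod_{Hg}gv_i)$. It follows that, for the module structure of Step 1, $N(X\otimes R^{hH})$ is $I_h$-power torsion and $v_h$ acts invertibly on it.

**Step 3: reduction to modules killed by $I_h$.** Let $N_m(X)\subset N(X)$ consist of the elements whose image in $N(X\otimes R^{hH'})$ is killed by $I_h^m$, for every $H'\subset G$ of order $p^j$. Then $N_m\in\mathcal N$. We claim that, for $|H|=p^j$, the subgroup $N_m(X\otimes R^{hH})$ is the annihilator of $I_h^m$ in $N(X\otimes R^{hH})$.

By Lemma 2.2(c), there is an injection
$$N(X\otimes R^{hH}\otimes R^{hH'})\hookrightarrow\bigoplus_{H''}N(X\otimes R_1^{hH''}),$$
where $H''\subset H\times H'$ runs over the subgroups mapping isomorphically to both factors. This injection is linear for both actions of $\pi_0R$. The two copies of $I_h^m$ generate the same ideal in $\pi_0R_1$. So an element $z\otimes1$ is killed by one copy exactly when it is killed by the other. Since $z\mapsto z\otimes1$ is injective for $H'=H$, the claim follows.

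In particular, $N_0$ and $N/\bigcup_mN_m$ have level $\ge j+1$. It thus suffices to bound the quotients $N_{m+1}/N_m$ uniformly. We may assume from now on that $I_h$ kills the modules $N(X\otimes R^{hH})$, $|H|=p^j$, and that $v_h$ acts invertibly on them.

**Step 4: reduction to invariants.** Let $T_{(j)}=\prod R^{hH}$, the product over the subgroups $H\subset G$ of order $p^j$. Put
$$N^+(X)=H^0\big(N(X\otimes T_{(j)}^{\otimes\bullet+1})\big).$$
The map $N\to N^+$ is an isomorphism on $T_{(j)}$-modules. Because $G$ is a $p$-group, these include every $X\otimes R_k^{hH}$ with $|H|\le p^j$. The kernel and cokernel therefore have level $\ge j+1$, and it suffices to bound $N^+$.

Let $O=\coprod G_k/H$, over the subgroups of order $p^j$, and put $B^\bullet=\operatorname{Map}(O^{\bullet+1},R_k)^{hG_k}$. For $|H'|=p^j$, all stabilisers of the chart $(R_k\otimes R,G_k\times H')$ have order at most $p^j$. By Lemma 2.2(c), the complex $T^{\otimes k+1}\to B^\bullet$ becomes contractible after tensoring with $T_{(j)}$. Each $B^i$ is a $T_{(j)}$-module. Hence
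$$N^+(T^{\otimes k+1})=H^0N^+(B^\bullet)=H^0N(B^\bullet)=\Big(\bigoplus_{H\subset G_k,\ |H|=p^j}N(R_k^{hH})\Big)^{G_k}.\tag{5}$$
The last equality holds because orbits in $O\times O$ with smaller stabiliser contribute zero. The identification is given by restriction maps, so it is compatible with cofaces.

**Step 5: descent.** Tensor (5) with $\kappa$ over $\mathbb F_p$. Let $\bar Y_k$ be the locus of height exactly $h$ in $Y_k$, base changed to $\kappa$. By (4) and Step 3, we obtain the sections of a cartesian family of quasi-coherent sheaves on the stacks
$$\mathcal X_k=\Big[\coprod_{|H|=p^j}\bar Y_k^H\Big/G_k\Big].$$

Let $\tilde Y$ be the affine $\kappa$-scheme of $G$-tuples of coordinates on $\Gamma_h$ with $\Delta$ invertible. By Lazard's classification of formal groups, $\tilde Y^{k+1}\to\bar Y_k$ is an $S_h$-torsor. The group $G$ acts freely on $\tilde Y$. With $P=\tilde Y/G$ we get
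$$[\bar Y_k/G_k]=[P^{k+1}/S_h].$$

The stack $\mathcal X_k$ classifies an object of this stack together with a finite étale closed subgroup of order $p^j$ of its automorphism group. The space of subgroups of $S_h$ of order $p^j$ is a finite disjoint union of orbits $S_h/W_F$, where $W_F$ is the normaliser of $F$. Using the second presentation, we find
$$\mathcal X_k=\coprod_F\big[(P^F)^{k+1}/W_F\big].$$

The stabilisers of $S_h$ on $P$ embed in $G$, so they are finite. Every finite $p$-subgroup $F'\subset W_F$ fixes a $\kappa$-point of $P^F$, by $(*)$ applied to $F'F$. In particular $P^F$ is nonempty.

Faithfully flat descent now gives discrete $\kappa[W_F]$-modules $M_F$ such that our complex is
$$\bigoplus_F\big(M_F\otimes\mathcal O(P^F)^{\otimes\bullet+1}\big)^{W_F}.$$
Lemma 3.2 bounds its cohomology independently of $N$. This completes the induction. ∎

## 4. Bounded below models and linearisation

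Let $\mathcal P$ be the $\infty$-category of additive presheaves of spectra on finite spectra. It carries the Day convolution product and the pointwise $t$-structure; compare [Ps]. The functor
$$\nu X=\tau_{\ge0}\operatorname{map}(-,X)$$
is symmetric monoidal and preserves filtered colimits. The objects $\nu c$, for $c$ finite, are dualisable compact generators. There is a symmetric monoidal colimit-preserving functor $\operatorname{Re}$ from $\mathcal P$ to spectra with $\operatorname{Re}\nu X=X$.

An algebra $\Phi$ is *idempotent* if $\Phi\to\Phi\otimes\Phi$ is an equivalence. Call a ring *admissible* if it is a finite product of rings $R^{hG}$ coming from charts. Admissible rings are closed under tensor products.

**Proposition 4.1.** *There is a tower $\cdots\to\Phi_2\to\Phi_1$ of bounded below idempotent algebras in $\mathcal P$ with $\operatorname{Re}\Phi_n=L_n\mathbb S$. There are also admissible rings $B_n$, each a factor of the next, such that $\nu B_n$ is a descendable $\Phi_n$-algebra.*

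*Proof.* Fix $n$, take $T$ and $d$ as in Theorem 3.1, and put $\Phi=\operatorname{Tot}\nu(T^{\otimes\bullet+1})$. By that theorem, $\Phi$ is $(-d)$-connective and $X\mapsto\operatorname{Tot}\nu(X\otimes T^{\otimes\bullet+1})$ preserves filtered colimits. Therefore
$$\Phi\otimes\nu X\simeq\operatorname{Tot}\nu(X\otimes T^{\otimes\bullet+1}),\tag{6}$$
since this holds for finite $X$ by duality. In particular $\Phi\otimes\nu T\simeq\nu T$.

We show that $\Phi$ lies in the thick ideal generated by $\nu T$. Put $Z_0=L_n\mathbb S$ and define $Z_{s+1}$ by the cofibre sequence
$$Z_s\to T\otimes Z_s\to Z_{s+1}\xrightarrow{\partial}\Sigma Z_s.\tag{7}$$
For a spectrum $X$, let $D^s\subset\pi_*(X\otimes Z_s)$ be the image of $\partial$. The vanishing of $E_2^{s+1}$ shows that $\partial\colon D^{s+1}\to D^s$ is surjective for $s\ge d$. By descendability, long composites of $\partial$ are zero. Hence $D^s=0$ for $s\ge d$, and $\nu$ preserves (7) for these $s$.

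Every spectrum $X$ sits in a cofibre sequence $V_1\to V_0\to X$ with phantom boundary map, where the $V_i$ are retracts of sums of finite spectra [CS]. The functor $\nu$ preserves such a sequence, and $\operatorname{map}(\nu V_i,\nu Y)$ is connective. So every map $\nu X\to\Sigma^2\nu Y$ is zero. Applying this to $\nu Z_{d+2}\to\Sigma^2\nu Z_d$ shows that $\nu Z_d$ is a retract of the fibre of
$$\nu(T\otimes Z_d)\to\nu(T\otimes Z_{d+1}).$$

The sequences (7) split after tensoring with $T$. By (6), the functor $\Phi\otimes\nu(-)$ therefore preserves all of them. Thus $\Phi=\Phi\otimes\nu Z_0$ lies in the thick subcategory generated by the $\nu(T\otimes Z_s)$ with $s\le d+1$.

It follows that $\Phi$ is idempotent, that $\nu T$ is descendable over $\Phi$, and that $\operatorname{Re}\Phi=\operatorname{Tot}T^{\otimes\bullet+1}=L_n\mathbb S$.

For $n=1$ take $\Phi_1=\Phi$ and $B_1=T$. For $n>1$ put
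$$\Phi_n=\Phi_{n-1}\times_{\Phi_{n-1}\otimes\Phi}\Phi,\qquad B_n=B_{n-1}\times T.$$
The fibre of the unit of $\Phi_n$ is the tensor product of the corresponding fibres for $\Phi_{n-1}$ and $\Phi$. So $\Phi_n$ is idempotent. The remaining properties follow from the pullback. ∎

Let $\mathcal D_n$ be the category of compact $\Phi_n$-modules in $\mathcal P$. The functor $\operatorname{Re}$ gives a map of towers $\mathcal D_n\to\operatorname{Perf}(L_n\mathbb S)$.

A localising invariant $E$ is *truncating* if $E(A)\simeq E(\pi_0A)$ for all connective $\mathbb E_1$-rings $A$. The fibre of the trace $K\to TC$ is truncating [DGM].

**Theorem 4.2.** *Let $\Phi$ be a bounded below idempotent algebra in $\mathcal P$, and let $\mathcal D$ be its category of compact modules. If $E$ is truncating, then so is $E'=E(\mathcal D\otimes-)$.*

*Proof.* Suppose $\Phi$ is $(-d)$-connective. We first show that $E'$ inverts every map $A\to A'$ of connective $\mathbb E_1$-rings whose fibre $I$ is $(d+1)$-connective.

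Regard both rings as algebras in $\mathcal P$ and form
$$A''=A'\times_{\Phi\otimes A'}(\Phi\otimes A).$$
Then $\Phi\otimes A''=\Phi\otimes A$. The four categories of modules in $\mathcal P$ form a pullback square. Indeed, the comparison functor is fully faithful because $A''$ is a pullback. Its right adjoint sends a compatible pair $(M',M)$ to $M'\times_{\Phi\otimes M'}M$. If this vanishes, tensoring with $\Phi$ gives $M=0$, and then $M'=0$. So the right adjoint is conservative.

Moreover, base change along $A'\to\Phi\otimes A'$ has a fully faithful right adjoint. By [Ta], localising invariants send the compact objects of such a square to a pullback. It therefore suffices to show that $E$ inverts base change along $A''\to A'$ on compact modules in $\mathcal P$.

That map has $1$-connective fibre $\Phi\otimes I$. Both module categories are generated by the free modules on the $\nu c$. These generators have connective mapping spectra, and base change is an equivalence on their homotopy categories. Truncating invariants invert such functors by the main theorem of Elmanto and Sosnilo [ES].

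Thus $E'(A)\simeq E'(\tau_{\le m}A)$ for all connective $A$ when $m=d$. We now lower $m$. Assume the statement for some $m\ge1$, let $A$ be connective and $m$-truncated, and put $A'=\tau_{<m}A$. There is a pullback
$$A=A'\times_{A'\oplus\Sigma^{m+1}\pi_mA}A'.$$

The main theorem of Land and Tamme [LT] gives an $\mathbb E_1$-ring $A^\odot$ with underlying spectrum $A'\otimes_AA'$, mapping to $A'\oplus\Sigma^{m+1}\pi_mA$, such that
$$E'(A)\simeq E'(A')\times_{E'(A^\odot)}E'(A').$$
The map $A'\to A^\odot$ has $(m+1)$-connective cofibre and has a retraction. It is therefore an equivalence on $\tau_{\le m}$, and $E'$ inverts it. Hence $E'(A)\simeq E'(A')$. Descending to $m=0$ proves the theorem. ∎

Let $C=\operatorname{fib}(\mathbb S\to THH(\mathbb Z_{(p)}))$, a cyclotomic spectrum. Theorem 4.2 computes the fibre of linearisation with coefficients in $\mathcal D_n$:
$$\operatorname{fib}\big(K(\mathcal D_n)\to K(\mathcal D_n\otimes\mathbb Z)\big)\simeq TC\big(THH(\mathcal D_n)\otimes C\big).\tag{8}$$

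## 5. Idempotents in topological Hochschild homology

### 5.1. A function on automorphisms

Let $\sigma$ be an automorphism of a formal group of finite height $h$ over an algebraically closed field of characteristic $p$. It is a unit in the maximal order of a central division algebra over $\mathbb Q_p$ of dimension $h^2$. Define
$$\lambda(\sigma)=\frac1h\log\operatorname{Nrd}(\sigma)=\frac{\log f(0)}{\deg f}\in\mathbb Q_p,$$
where $f$ is the minimal polynomial of $\sigma$ over $\mathbb Q_p$. The function $\lambda$ is a homomorphism, so it is invariant under conjugation and kills torsion. For a scalar $a\in\mathbb Z_p^\times$ we have $\lambda(a)=\log a$.

**Lemma 5.1.** *Let $\sigma$ be an automorphism of a formal group law of bounded height over an $\mathbb F_p$-algebra $A$. Then $y\mapsto\lambda(\sigma_y)$ is a continuous function $\operatorname{Spec}A\to\mathbb Q_p$.*

*Proof.* On the locus of height $h$, the formal group becomes isomorphic to $\Gamma_h$ over a surjective integral cover. There $\sigma$ is a continuous map to $S_h$. So the function is continuous on each of finitely many strata, and the preimage of a clopen set is constructible.

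It remains to prove invariance under specialisation, for which we may assume that $A$ is a domain. Let $f\in\mathbb Z_p[t]$ be the minimal polynomial at the generic point. Then $f(\sigma)=0$ over $A$, and hence at every point. Since $f$ is irreducible, it is the minimal polynomial at every point. ∎

For an admissible ring $B$, put
$$\Lambda(B)=\pi_0(B\otimes B)\big/\big(p,\ b\otimes1-1\otimes b : b\in\pi_0B\big).$$
This construction preserves finite products. Let $B=R^{hG}$. By Lemma 2.2(b), every geometric point of $\Lambda(B)$ is represented by a point $y$ of $\pi_0R/p$ and an automorphism $\sigma$ of $\Gamma_y$. The pair is unique up to translating by $G$ and multiplying $\sigma$ by an element of the finite group $G_y$.

So $\lambda(\sigma)$ is well defined. It is continuous by Lemma 5.1, because $\operatorname{Spec}\Lambda(R)\to\operatorname{Spec}\Lambda(B)$ is closed and surjective. We obtain continuous functions
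$$\lambda\colon\operatorname{Spec}\Lambda(B)\to\mathbb Q_p,$$
compatible with projections onto factors and with the maps $B\to B\otimes B'$. For $r\in\mathbb Z$, let $\bar e_r\in\Lambda(B)$ be the idempotent of the clopen set where $\operatorname{val}\lambda=r$.

### 5.2. Hochschild homology with coefficients

Let $\mathcal A\subset\mathcal P$ be the full spectral subcategory on the objects $\nu c$. An object $M\in\mathcal P$ defines the $\mathcal A$-bimodule $\operatorname{map}(-,-\otimes M)$. Put
$$\Theta(M)=THH(\mathcal A;M),\qquad\Theta^{(p)}(M)=THH(\mathcal A;M,\dots,M).$$
The second spectrum is the cyclic bar construction with $p$ copies of $M$, on which $C_p$ acts by rotation. We use the following standard properties of cyclic bar constructions; see [BM], [NS, Chapter III] and [KMN].

1. Both functors are lax symmetric monoidal. The functor $\Theta$ is exact and preserves connective objects. Nonequivariantly, $\Theta^{(p)}(M)\simeq\Theta(M^{\otimes p})$. The functor $\Theta^{(p)}(-)^{tC_p}$ is exact, since the cross terms are induced.

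2. The Tate diagonal, applied in each simplicial degree, gives a natural map $\varphi\colon\Theta(M)\to\Theta^{(p)}(M)^{tC_p}$. Since $\Phi_n$ is idempotent, the functor $\mathcal A\to\mathcal D_n$ identifies both $\Theta(\Phi_n)$ and $\Theta^{(p)}(\Phi_n)$ with $THH(\mathcal D_n)$. It identifies $\varphi$ with the cyclotomic Frobenius. In particular, $THH(\mathcal D_n)$ is bounded below.

3. For a ring $B$, a map $f\colon c\to c\otimes B$ has a class $[f]\in\pi_0\Theta(\nu B)$. A cyclic chain of maps $f_i\colon c_{i-1}\to c_i\otimes B$, $i\in\mathbb Z/p$, has a class in $\pi_0\Theta^{(p)}(\nu B)$. Products are given by tensoring, and the equivalence in (1) composes the chain. The image of $\varphi[f]$ in $\hat H^0(C_p;\pi_0\Theta^{(p)}(\nu B))$ is $[f,\dots,f]$.

Any $z\in\pi_0(B\otimes B)$ can be written as $(w\otimes1)u$, with $u\colon\mathbb S\to c\otimes B$, $w\colon c\to B$ and $c$ finite. Define
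$$\epsilon(z)=\big[\,c\xrightarrow{w}B\xrightarrow{u\otimes1}c\otimes B\otimes B\to c\otimes B\,\big].\tag{9}$$
By cyclic invariance this does not depend on the choices. It is a ring homomorphism, and it sends both $b\otimes1$ and $1\otimes b$ to $[b]$. So for admissible $B$ it induces a map $\epsilon\colon\Lambda(B)\to\pi_0\Theta(\nu B)/p$. The idempotent $\epsilon(\bar e_r)$ lifts uniquely to an idempotent $e_r(B)$ of $\Theta(\nu B)^\wedge_p$.

The set of idempotents of a ring is the space of ring maps from $\mathbb S\times\mathbb S$ to it. This functor preserves limits. In particular, idempotents lift uniquely to homotopy fixed points of the circle. By descendability,
$$THH(\mathcal D_n)^\wedge_p=\operatorname{Tot}\Theta(\nu B_n^{\otimes\bullet+1})^\wedge_p.$$
The idempotents $e_r(B_n)$ therefore descend to idempotents
$$e_r\in\pi_0THH(\mathcal D_n)^\wedge_p,$$
compatibly in $n$. Write $\operatorname{can}$ for the canonical map from homotopy fixed points to the Tate construction.

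**Proposition 5.2.** *In $\pi_0THH(\mathcal D_n)^{tC_p}$ we have $\varphi(e_r)=\operatorname{can}(e_{r+1})$.*

*Proof.* Put $B=B_n$, $S=\Theta^{(p)}(\nu B)$ and $\Omega=\pi_0S/p$. We first reduce to an identity in $\hat H^0(C_p;\Omega)$.

By exactness and descendability,
$$THH(\mathcal D_n)^{tC_p}=\operatorname{Tot}\Theta^{(p)}(\nu B^{\otimes\bullet+1})^{tC_p}.$$
So idempotents can be compared in $S^{tC_p}$. This ring is $p$-complete, and its reduction mod $p$ is $\lim_m(\tau_{\le m}(S/p))^{tC_p}$ [NS, §I.2]. Each stage is built from finitely many $\Omega^{tC_p}$-modules. Hence an idempotent that dies in $\pi_0\Omega^{tC_p}=\hat H^0(C_p;\Omega)$ is zero.

It thus suffices to compare the two idempotents at each geometric point of $\hat H^0(C_p;\Omega)$. Such a point extends to a geometric point $x$ of $\Omega$ that kills all traces. By linear independence of characters, $x$ is $C_p$-invariant.

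Number the factors of $B^{\otimes p+1}$ as $p+1,p,\dots,1$ from left to right. Formula (9), now with $u\colon\mathbb S\to c\otimes B^{\otimes p}$ and with multiplication into the last factor, defines a ring map
$$\tilde\epsilon\colon\pi_0B^{\otimes p+1}\to\Omega.$$
Its restriction to the two outer factors is $\epsilon$, followed by the map induced by the inclusion of one factor $B\to B^{\otimes p}$.

Let $\epsilon_i$ be its restriction to the factors $(i+1,i)$, for $1\le i\le p$. For $z=(w\otimes1)u$, the class $\epsilon_i(z)$ is the cyclic chain with $c_i=c$, $f_i=u$ and $f_{i+1}=w$, all other objects and maps being units. So $C_p$ permutes the $\epsilon_i$ cyclically. Tensoring these $p$ chains gives the chain in which every map is (9). By property 3,
$$\varphi\epsilon(z)=\prod_{i=1}^p\epsilon_i(z)\quad\text{in }\hat H^0(C_p;\Omega).$$

Since $x$ is invariant, the points $x\epsilon_i$ are all equal. They factor through $\Lambda(B)$, because $\epsilon_1(b\otimes1)=\epsilon_2(1\otimes b)$. Let $t$ be the value of $\lambda$ at this point. We have $x\varphi\epsilon(z)=(x\epsilon_1(z))^p$, so $x(\varphi e_r)=1$ exactly when $\operatorname{val}t=r$.

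The point $x\tilde\epsilon$ is represented by one formal group and $p$ automorphisms $\sigma_1,\dots,\sigma_p$, each with $\lambda(\sigma_i)=t$. Its restriction to the outer factors is represented by their composite, on which $\lambda$ takes the value $pt$. So $x(\operatorname{can}e_{r+1})=1$ exactly when $\operatorname{val}(pt)=r+1$. The two conditions agree. ∎

## 6. Construction of the classes

By Bökstedt [Bö], the groups $\pi_iTHH(\mathbb Z_{(p)})$ are finite for $i>0$. They vanish for $0<i<2p-1$, and $\pi_{2p-1}$ is $\mathbb Z/p$.

It follows that $THH(\mathcal D_n)\otimes C$ is bounded below and that each of its homotopy groups is killed by a power of $p$. So both sides of (8) are already $p$-complete. **From now on all $K$-theory, $THH$ and $TC$ spectra, and their tensor products, are implicitly $p$-completed.** Classes constructed in (8) still map to integral $K$-theory.

Put $k=2p-3$. The group $\pi_kC=\mathbb Z/p$ is generated by a lift $\alpha$ of $\alpha_1\in\pi_k\mathbb S$. There is an exact sequence
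$$0\to\pi_{2p-1}THH(\mathbb Z_p)\to\pi_{2p-2}C\to\pi_{2p-2}\mathbb S\to0.$$

Let $\theta=\mathsf d\alpha$, where $\mathsf d$ is Connes' operator. This class maps to zero in $\pi_*\mathbb S$. It is nonzero, because the Hurewicz image of $\alpha$ in $\Sigma C=THH(\mathbb Z_{(p)})/\mathbb S$ is the generator of $H_{2p-2}(H\mathbb Z;\mathbb F_p)$, and $\mathsf d$ is nonzero on that generator [Bö].

Thus $\theta$ generates the left-hand group. The group $\pi_{2p-2}C$ is generated by $\theta$ and $\eta\alpha$, and $\eta\alpha=0$ for odd $p$.

**Proposition 6.1.** *For each $r$ there is a class*
$$\xi_r\in\pi_{2p-2}\lim_n\operatorname{fib}\big(K(\mathcal D_n)\to K(\mathcal D_n\otimes\mathbb Z)\big)$$
*whose trace in $THH(\mathcal D_1)\otimes C$ is $e_r\otimes\theta+e'\otimes\eta\alpha$, for some $e'\in\pi_0THH(\mathcal D_1)$.*

*Proof.* Let $\mathbb S[x]$ be the free $\mathbb E_1$-ring on a class of degree $k$. The two maps $\mathbb S[x]\to\mathbb S$ given by $x\mapsto\alpha_1$ and $x\mapsto0$ agree after linearisation. This gives a cyclotomic map
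$$C'=\operatorname{fib}\big(THH(\mathbb S[x])\xrightarrow{x\mapsto0}\mathbb S\big)\to C,\qquad x\mapsto\alpha.$$

We have the usual weight decomposition
$$C'=\bigoplus_{w\ge1}C'(w),\qquad C'(w)=S^1_+\wedge_{C_w}(S^k)^{\wedge w}.$$
The Frobenius multiplies weights by $p$. The connectivity of $C'(w)$ tends to infinity, so the sum is also a product. This remains true after tensoring with $THH(\mathcal D_n)$.

Filtering by weight, $TC(C')$ has layers $\Sigma C'(w)_{hS^1}$, which are $(kw+1)$-connective. The first layer is $S^{k+1}$, and it maps to $C'(1)=S^1_+\wedge S^k$ with degree $\pm1$ on the top cell. So there is a class $z\in\pi_{k+1}TC(C')$ whose image in $\pi_{k+1}C'$ is $\mathsf dx$, plus multiples of $\eta x$ and $x^2$ if $p=2$. Both of the latter map to $\eta\alpha$.

Recall from [NS] that $TC$ is the equaliser of $\varphi,\operatorname{can}\colon(-)^{hS^1}\to((-)^{tC_p})^{hS^1}$. The components $z_w\in\pi_{k+1}C'(w)^{hS^1}$ of $z$ therefore satisfy
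$$\varphi(z_w)=\operatorname{can}(z_{pw}),\qquad\operatorname{can}(z_w)=0\ \text{ for }p\nmid w.$$

Since idempotents commute with limits, the $e_r$ lie in $\pi_0\lim_nTHH(\mathcal D_n)^{hS^1}$, and Proposition 5.2 holds in $\pi_0\lim_n(THH(\mathcal D_n)^{tC_p})^{hS^1}$. Hence
$$\big(e_{r+\operatorname{val}w}\otimes z_w\big)_{w\ge1}\in\pi_{k+1}\lim_n\big(THH(\mathcal D_n)\otimes C'\big)^{hS^1}$$
is equalised by $\varphi$ and $\operatorname{can}$. Choose a lift to $\lim_nTC(THH(\mathcal D_n)\otimes C')$, map along $C'\to C$, and apply (8). ∎

We also write $\xi_r$ for the image of this class in $\pi_{2p-2}\lim_nK(L_n\mathbb S)$.

## 7. Detection at height one

Let $L=KU_p^{h\mu_{p-1}}$ and $\ell=\tau_{\ge0}L$. The ring $L$ is admissible, and $\pi_*\ell=\mathbb Z_p[v_1]$. Let $\mathbb Z$ act through the Adams operation $\psi^{1+p}$. It multiplies $v_1$ by $\gamma=(1+p)^{p-1}$.

### 7.1. Dévissage

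The argument here is a variant of the dévissage in [Le].

Let $\mathcal H$ be the abelian category of finitely generated $\mathbb Z_p$-modules with an automorphism $\psi$ that is annihilated by a product of factors $\psi-\gamma^m$, $m\in\mathbb Z$. Let
$$\mathcal E\subset\operatorname{Perf}(\ell)^{h\mathbb Z},\qquad\mathcal E_0\subset\operatorname{Perf}(\mathbb Z_p)^{h\mathbb Z}$$
consist of the objects whose homotopy groups lie in $\mathcal H$. Let $\mathcal E'\subset\operatorname{Perf}(L)^{h\mathbb Z}$ be the thick subcategory generated by the image of $\mathcal E$.

Using base change along $\ell\to\mathbb Z_p$, put
$$F_{\mathcal E}=\operatorname{fib}\big(K(\mathcal E)\to K(\mathcal E_0)\big),\qquad F_{\mathbb S}=\operatorname{fib}\big(K(\mathbb S_p)\to K(\mathbb Z_p)\big).$$
The unit gives a map $F_{\mathbb S}\to F_{\mathcal E}$.

**Lemma 7.1.** *If a class in $\pi_{2p-2}F_{\mathcal E}$ maps into the image of $K_{2p-2}(\mathbb S_p)\to K_{2p-2}(\mathcal E')$, then it comes from $\pi_{2p-2}F_{\mathbb S}$.*

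*Proof.* In the quotient of $\mathcal E$ by its bounded objects, the mapping spectra are
$$\operatorname{colim}_i\operatorname{map}_\ell(\tau_{\ge i}M,M')^{h\mathbb Z}\simeq\operatorname{map}_L\big(M[v_1^{-1}],M'[v_1^{-1}]\big)^{h\mathbb Z},$$
because $(-)^{h\mathbb Z}$ is a finite limit. So the idempotent completion of this quotient is $\mathcal E'$.

The bounded objects of $\mathcal E$ and the category $\mathcal E_0$ both have bounded $t$-structures with noetherian heart $\mathcal H$. By the theorem of the heart [Ba, AGH], both have $K$-theory $K(\mathcal H)$. Restriction of scalars therefore gives a cofibre sequence
$$K(\mathcal E_0)\to K(\mathcal E)\to K(\mathcal E').$$

The Postnikov filtration of the bimodule $\mathbb Z_p\otimes_\ell\mathbb Z_p$ shows that the composite $K(\mathcal E_0)\to K(\mathcal E)\to K(\mathcal E_0)$ is $1-q$. Here $q$ is the twist that replaces $\psi$ by $\gamma\psi$. Let $\bar K$ be the cofibre of $1-q$. We obtain a map of fibre sequences
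$$\begin{array}{ccccc}F_{\mathbb S}&\to&K(\mathbb S_p)&\to&K(\mathbb Z_p)\\ \downarrow&&\downarrow&&\downarrow\\ F_{\mathcal E}&\to&K(\mathcal E')&\to&\bar K.\end{array}$$

Quillen's localisation and dévissage theorems, applied to the finite modules in $\mathcal H$, give a cofibre sequence
$$K(\mathbb F_p)\to K(\mathcal H)\to\bigoplus_{m\in\mathbb Z}K(\mathbb Q_p).$$
The twist $q$ is the identity on the first term and the shift on the last. Comparing with the localisation sequence for $\mathbb Z_p$ shows that the cofibre of $K(\mathbb Z_p)\to\bar K$ is $\Sigma K(\mathbb F_p)\simeq\Sigma H\mathbb Z_p$.

So the right vertical map is an isomorphism on $\pi_i$ for $i\ge2$. A diagram chase proves the lemma. ∎

### 7.2. Twisted traces

Let $a=(1+p)^m$ with $m\ge1$. Write $THH(\ell;\psi^a)$ for Hochschild homology with coefficients in $\ell$ twisted by $\psi^a$. It is the coequaliser of $\mathrm{id}$ and $\psi^a$ in $\mathbb E_\infty$-rings.

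Every object of $\mathcal E$ has a natural $\psi^a$-semilinear automorphism. This gives a map $THH(\mathcal E)\to THH(\ell;\psi^a)$, and compatibly a map $THH(\mathcal E_0)\to THH(\mathbb Z_p)$. Composing with the Dennis trace and passing to fibres, we get
$$\chi_a\colon F_{\mathcal E}\to C_a:=\operatorname{fib}\big(THH(\ell;\psi^a)\to THH(\mathbb Z_p)\big).$$
On $F_{\mathbb S}$, this is the Dennis trace $F_{\mathbb S}\to C$ followed by the unit $C\to C_a$.

**Lemma 7.2.** *In $\pi_{2p-2}C_a$ we have $\theta\ne0$ and $\eta\alpha=0$.*

*Proof.* We have
$$\mathbb F_p\otimes_\ell THH(\ell;\psi^a)\simeq\mathbb F_p\otimes_{\mathbb F_p\otimes\ell}\mathbb F_p.$$
Below degree $4p-4$, the mod $p$ homology of $\ell$ has one class in degree $0$ and one in degree $2p-2$. So in degrees at most $2p$, the displayed spectrum has one class in degree $0$ and one in degree $2p-1$.

Through degree $2p-1$, the $\ell$-module $THH(\ell;\psi^a)$ thus agrees with the cofibre of a map $cv_1\colon\Sigma^{2p-2}\ell\to\ell$, with $c\in\mathbb Z_p$. The nonzero element $(a^{p-1}-1)v_1$ dies in the coequaliser, so $c\ne0$. Hence $THH(\ell;\psi^a)$ has no homotopy in degrees $2p-3$ and $2p-1$.

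It follows that $\pi_{2p-3}C_a=0$, which kills $\alpha$. It also follows that the boundary map $\pi_{2p-1}THH(\mathbb Z_p)\to\pi_{2p-2}C_a$ is injective, so $\theta\ne0$. ∎

Construction 2.3 gives a unit-preserving map $B_1\to E_1$, and $L$ is a unital retract of $E_1$. So $L\to L\otimes B_1$ is split injective. In particular $\nu L$ is a $\Phi_1$-algebra.

The functor $M\mapsto(M\otimes\nu L)(\mathbb S)$ therefore sends $\Phi_1\otimes\nu c$ to $\tau_{\ge0}(c\otimes L)\in\mathcal E$, and it defines an exact functor
$$\rho\colon\mathcal D_1\to\mathcal E.$$
We have $\rho(M)[v_1^{-1}]\simeq\operatorname{Re}(M)\otimes L$, as one checks on generators. The composite $\mathcal D_1\to\mathcal E_0$ extends over $\mathcal D_1\otimes\mathbb Z$, so we obtain classes $\rho\xi_r\in\pi_{2p-2}F_{\mathcal E}$.

**Lemma 7.3.** *The class $\chi_a(\rho\xi_r)$ equals $\theta$ if $r=\operatorname{val}(\log a)$, and is zero otherwise.*

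*Proof.* Let $\tau_a$ be the composite $THH(\mathcal D_1)\to THH(\mathcal E)\to THH(\ell;\psi^a)$. The map induced on fibres factors as
$$THH(\mathcal D_1)\otimes C\xrightarrow{\tau_a\otimes1}THH(\ell;\psi^a)\otimes C\to C_a.$$
By Proposition 6.1 and Lemma 7.2, we get $\chi_a(\rho\xi_r)=\tau_a(e_r)\,\theta$, where $\tau_a(e_r)\in\pi_0THH(\ell;\psi^a)=\mathbb Z_p$. We need this number only mod $p$.

On mapping spectra, $\rho$ factors through base change to $\nu L$. So $\tau_a$ factors through $\Theta(\Phi_1)\to\Theta(\nu L)$. The image of $e_r$ there is $e_r(L)$, since the two agree after the split injection induced by $L\to L\otimes B_1$.

The resulting map $\pi_0\Theta(\nu L)\to\mathbb Z_p$ sends $[f]$ to the trace of $\psi^a\circ f$ on $\tau_{\ge0}(c\otimes L)$. For $z=(w\otimes1)u$, the endomorphism (9) factors through $\ell$. By cyclic invariance its twisted trace is the scalar
$$w\circ\psi^a\circ u=\mu(1\otimes\psi^a)(z),$$
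where $\mu$ is the multiplication of $L$.

Mod $p$, this is the point of $\Lambda(L)$ given by the scalar automorphism $a^{\pm1}$ of the multiplicative formal group. There $\lambda=\pm\log a$. So $\bar e_r$ takes the value one exactly when $r=\operatorname{val}(\log a)$. ∎

### 7.3. Proof of Theorem A

Let $\xi=\sum_{r\ge2}c_r\xi_r$ be a finite sum whose image in $K_{2p-2}(L_1\mathbb S_p)$ comes from $K_{2p-2}(\mathbb S_p)$. Apply the functor $\operatorname{Perf}(L_1\mathbb S_p)\to\mathcal E'$ given by base change to $L$. This shows that $\rho\xi$ satisfies the hypothesis of Lemma 7.1, so it comes from $F_{\mathbb S}$.

Therefore $\chi_a(\rho\xi)$ is the image of a class in $\pi_{2p-2}C$ that does not depend on $a$. By Lemma 7.2, there is a constant $c\in\mathbb F_p$ with $\chi_a(\rho\xi)=c\,\theta$ for all $a$. Lemma 7.3 gives
$$c_{\operatorname{val}(\log a)}\equiv c\pmod p$$
whenever $\operatorname{val}(\log a)\ge2$.

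As $a$ runs over the positive powers of $1+p$, the valuation of $\log a$ takes every value $r\ge2$. Almost all $c_r$ are zero, so $c=0$. Hence $p$ divides every $c_r$.

The targets of (1) and (2), and their $p$-completions, all receive the classes $\xi_r$ and map compatibly to $K(L_1\mathbb S_p)^\wedge_p$. In each of the four cokernels, the subgroup generated by the $\xi_r$ therefore surjects onto $\bigoplus_{r\ge2}\mathbb F_p$. ∎

## References

- [AGH] B. Antieau, D. Gepner, J. Heller, *K-theoretic obstructions to bounded t-structures*, Invent. Math. 216 (2019).
- [Ba] C. Barwick, *On exact ∞-categories and the Theorem of the Heart*, Compos. Math. 151 (2015).
- [BHLS] R. Burklund, J. Hahn, I. Levy, T. Schlank, *K-theoretic counterexamples to Ravenel's telescope conjecture*, arXiv:2310.17459.
- [BM] A. Blumberg, M. Mandell, *Localization theorems in topological Hochschild homology and topological cyclic homology*, Geom. Topol. 16 (2012).
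- [BMY1] A. Blumberg, M. Mandell, A. Yuan, *A version of Waldhausen's chromatic convergence for TC*, arXiv:2106.00849.
- [BMY2] A. Blumberg, M. Mandell, A. Yuan, *Chromatic convergence for the algebraic K-theory of the sphere spectrum*, arXiv:2110.03733.
- [Bö] M. Bökstedt, *The topological Hochschild homology of $\mathbb Z$ and $\mathbb Z/p$*, Bielefeld preprint, 1985.
- [CS] J. D. Christensen, N. Strickland, *Phantom maps and homology theories*, Topology 37 (1998).
- [DDMS] J. Dixon, M. du Sautoy, A. Mann, D. Segal, *Analytic pro-p groups*, 2nd ed., Cambridge University Press, 1999.
- [DGM] B. Dundas, T. Goodwillie, R. McCarthy, *The local structure of algebraic K-theory*, Springer, 2013.
- [Dr] A. Dress, *Contributions to the theory of induced representations*, in Lecture Notes in Math. 342, 1973.
- [ES] E. Elmanto, V. Sosnilo, *On nilpotent extensions of ∞-categories and the cyclotomic trace*, arXiv:2010.09155.
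- [GHMR] P. Goerss, H.-W. Henn, M. Mahowald, C. Rezk, *A resolution of the K(2)-local sphere at the prime 3*, Ann. of Math. 162 (2005).
- [He] H.-W. Henn, *On finite resolutions of K(n)-local spheres*, in *Elliptic cohomology*, Cambridge University Press, 2007.
- [HHR] M. Hill, M. Hopkins, D. Ravenel, *On the nonexistence of elements of Kervaire invariant one*, Ann. of Math. 184 (2016).
- [Hü] T. Hüttemann, *The linearisation map in algebraic K-theory*, Forum Math.; arXiv preprint, 2005.
- [KMN] A. Krause, J. McCandless, T. Nikolaus, *Polygonic spectra and TR with coefficients*, arXiv:2302.07686.
- [Le] I. Levy, *The algebraic K-theory of the K(1)-local sphere via TC*, arXiv:2209.05314.
- [LT] M. Land, G. Tamme, *On the K-theory of pullbacks*, Ann. of Math. 190 (2019).
- [Ma] A. Mathew, *The Galois group of a stable homotopy theory*, Adv. Math. 291 (2016).
- [MNN] A. Mathew, N. Naumann, J. Noel, *Derived induction and restriction theory*, Geom. Topol. 23 (2019).
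- [MS] J. McClure, R. Staffeldt, *The chromatic convergence theorem and a tower in algebraic K-theory*, Proc. Amer. Math. Soc. 118 (1993).
- [NS] T. Nikolaus, P. Scholze, *On topological cyclic homology*, Acta Math. 221 (2018).
- [Ps] P. Pstrągowski, *Synthetic spectra and the cellular motivic category*, Invent. Math. 232 (2023).
- [Ra] D. Ravenel, *Nilpotence and periodicity in stable homotopy theory*, Princeton University Press, 1992.
- [Se] J.-P. Serre, *Cohomologie des groupes discrets*, in *Prospects in mathematics*, Princeton University Press, 1971.
- [Ta] G. Tamme, *Excision in algebraic K-theory revisited*, Compos. Math. 154 (2018).
- [W] F. Waldhausen, *Algebraic K-theory of spaces, localization, and the chromatic filtration of stable homotopy*, in Lecture Notes in Math. 1051, 1984.
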